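# Stability of the Brunn–Minkowski inequality: the dependence on the volume ratio and the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove stability estimates for the Brunn–Minkowski inequality for arbitrary measurable sets in $\mathbb R^n$. They are optimal in the deficit and in the volume ratio, and optimal in $n$ up to polynomial factors. They hold under an explicit smallness condition, and the proof uses no earlier Brunn–Minkowski stability theorem.

## 1. Introduction

Throughout, $0<t<1$, $s=1-t$, $\tau=\min(t,s)$, and $|\cdot|$ is outer Lebesgue measure. For measurable $A,B\subset\mathbb R^n$ with $|A|=|B|=1$, put
$$\delta=\delta(A,B)=|tA+sB|-1,\qquad \omega(A,B)=\inf_{x\in\mathbb R^n}|\operatorname{co}(A\cup(B+x))|-1 .$$
A sum $X+Y$ of sets of unequal volumes reduces to this case: dilate both sets to volume one and take $t=|X|^{1/n}/(|X|^{1/n}+|Y|^{1/n})$.

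### Previous results

Christ [C1] proved that $\omega\to0$ as $\delta\to0$, for fixed $n$ and $\tau$ bounded below. Figalli and Jerison [FJ] obtained a power-type bound. The best general result I know of is due to Figalli, van Hintum and Tiba [FHT1] (see also [FHT2]): if $\delta<d_{n,t}$, then
$$|\operatorname{co}A\setminus A|+|\operatorname{co}B\setminus B|\le \tau^{-cn^8}\delta,\qquad \omega(A,B)\le c_n\sqrt{\delta/\tau}.$$
Here $c_n$ and $d_{n,t}$ are not given explicitly. The optimal dependence on $t$ in the first estimate is left there as a conjecture.

More is known in special cases.

- For $A=B$, van Hintum, Spink and Tiba [HST1] proved $|\operatorname{co}A\setminus A|\le(4n)^{5n}\delta/\tau$ for small $\delta$. They also showed that the dimensional constant must be at least $2^{n-1}/n$.
- For $n=2$, the optimal dependence on $t$ follows from [HST2]. We therefore assume $n\ge3$.
- For convex sets, bounds on the symmetric difference with constants polynomial in $n$ go back to Figalli, Maggi and Pratelli [FMP].

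### The new result

A convex body is *isotropic* if its uniform probability measure has mean zero and identity covariance. Let $\psi=\psi_n$ be the least number $\ge1$ such that
$$\int_K|f|\le\psi\int_K|\nabla f|$$
for every isotropic $K\subset\mathbb R^n$ and every Lipschitz $f$ with median zero on $K$. Klartag [K] proved $\psi_n\le C\sqrt{\log n}$. The recent preprints [SZ, BKL] give $\psi_n\le C$; our proof does not depend on them.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $n\ge3$, and let $A,B\subset\mathbb R^n$ be measurable sets of volume one with $\delta=\delta(A,B)\le(\tau/n)^{Cn^2}$. Then*
$$|\operatorname{co}A\setminus A|\le Cn^4\psi^2\,\frac{\delta}{t\,s^{n-1}},\qquad |\operatorname{co}B\setminus B|\le Cn^4\psi^2\,\frac{\delta}{s\,t^{n-1}},\tag{1}$$
$$\omega(A,B)\le Cn\psi\sqrt{\delta/\tau}.\tag{2}$$

**Sharpness of (1).** Take $B=[0,1]^n$ and $A=B\cup\{(1+h)e_n\}$ with $h>0$ small. Then $|\operatorname{co}A\setminus A|=h/n$ and $\delta=ts^{n-1}h$. So for every $t$, the factor $Cn^4\psi^2$ cannot be replaced by anything smaller than $1/n$.

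**Sharpness of (2).** Take $m=\lfloor n/2\rfloor$, $A=[0,1]^n$ and $B=[0,e^h]^m\times[0,e^{-h}]^m\times[0,1]^{n-2m}$. As $h\to0$, we have $\delta\sim mtsh^2$ and $\omega\ge1-e^{-mh}$. So the factor in (2) must be at least $c\sqrt n$.

Theorem 1 therefore gives four improvements.

1. For $t\le1/2$, the factor $t^{-cn^8}$ is replaced by the optimal powers: $t^{-1}$ for $A$ and $t^{-(n-1)}$ for $B$.
2. For $t=1/2$, the best constant in linear stability is $2^{n+O(\log n)}$. This is new even for $A=B$.
3. The constant $c_n$ for arbitrary sets is at most $Cn\psi_n$.
4. The smallness threshold is explicit and polynomial in $\tau$.

I do not claim that the polynomial factors or the threshold are optimal. The sharp threshold for having any bound on the convex hulls is $\tau^n$ [HK].

### Method and conventions

The main new step (§§2–3) is an approximate form of Minkowski's inequality that the centroid of a convex body lies at least $1/(n+1)$ of the width away from each supporting hyperplane. It yields (1) inside a simplicial cone. In §4 the cones are glued together using an $L^2$ estimate for radial functions.

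Several ideas are borrowed. Combining transport with a trace inequality comes from [FMP], and bringing in $\psi_n$ from [KM]. Decomposing into cones and filling in the interior come from [HST1, FHT1]. Using a symmetrization flow to reach the perturbative regime comes from [C2].

The letter $C$ denotes absolute constants. We put $N=n/\tau\ge6$ and $k=n-1$, and write $O_*(X)$ for a quantity of size at most $N^CX$. A set is *polyhedral* if it is a finite union of compact convex polytopes. An isotropic body $K$ satisfies [KLS]
$$B(0,1)\subset K\subset B(0,n+1),\quad\text{and hence}\quad -K\subset(n+1)K .$$

## 2. A one-dimensional lemma

**Lemma 2.** *Let $0<x_0\le1/2$, $D\ge0$ and $E(\nu)=D\nu^{-k}$. Let $u,v:[0,1]\to\mathbb R$ be continuous on $[sx_0,1]$, with $u(0)=u(1)=0$. Suppose that*
$$tu(\nu)+sv(\nu)\le tu(\lambda)+sv(\mu)+E(\nu)\tag{3}$$
*whenever $\lambda,\mu\in[0,1]$ and $\nu=t\lambda+s\mu\ge sx_0$. Then*
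$$\int_{x_0}^1u_+(x)\,nx^k\,dx\le\frac{28nD}{ts^k}.$$

**Proof.** Put $H=D/((k-1)ts^k)$ and $q=n/(n+1)$. Fix $x\in[x_0,q]$, and let $\hat u$ be the greatest convex minorant of $u$ on $[sx,1]$.

*Step 1: $u$ is close to $\hat u$.* Let $sx\le a<b\le1$ and $y\in[a,b]$. Move $(\lambda,\mu)$ along the path
$$(a,a)\to(a,y)\to(b,y)\to(b,b).$$
Along it, $\nu$ increases from $a$ to $b$. Integrating (3) with respect to $d\nu$ gives
$$ts\int_a^b(u+v)\le ts\big[(y-a)u(a)+(b-y)u(b)+(b-a)v(y)\big]+\int_a^bE .$$
When we average over $y\in[a,b]$, the terms in $v$ cancel:
$$\int_a^bu\le(b-a)\frac{u(a)+u(b)}2+\frac1{ts}\int_a^bE .$$
On each component of $\{u>\hat u\}$, the function $\hat u$ is affine and equals $u$ at the endpoints. Summing over the components,
$$\int_{sx}^1(u-\hat u)\le\frac1{ts}\int_{sx}^\infty E=Hx^{1-k}.\tag{4}$$

*Step 2: a periodic orbit.* For $y\in[x/q,1]$, define
$$\mu_0=\frac{1-s^n}{1-s^{n+1}}\,y,\qquad\mu_1=s\mu_0,\qquad\mu_{j+1}=ty+s\mu_j\quad(1\le j\le n).$$
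Then $\mu_{n+1}=\mu_0\ge qy$, and all $\mu_j$ lie in $[sqy,y]$. Summing the recurrences gives $\sum_{j=1}^{n+1}\mu_j=ny$.

Apply (3) to these $n+1$ steps, once with $\lambda=0$ and $n$ times with $\lambda=y$, and add. Again the terms in $v$ cancel. By Jensen's inequality,
$$\hat u(qy)\le\frac1{n+1}\sum_{j=1}^{n+1}u(\mu_j)\le qu(y)+\frac{E(sqy)}t.\tag{5}$$
Taking $y=1$, and using convexity and $\hat u(1)=0$, we also get $\hat u\le E(sq)/t$ on $[q,1]$.

*Step 3: iteration.* Let $W(x)=\int_x^1u_+$. By (4) and (5), for $x\in[x_0,q]$,
$$W(x)\le Hx^{1-k}+q^2W(x/q)+\frac1t\int_x^qE(sz)\,dz+\frac{(1-q)E(sq)}t .$$
The last two terms are at most $Hx^{1-k}$ and $eH$ respectively. Hence
$$W(x)\le q^2W(x/q)+5Hx^{1-k}.$$

Let $M=\max_{[x_0,1]}x^{k-1}W(x)$. If the maximum is attained in $[x_0,q]$, then $M\le q^nM+5H\le M/2+5H$. Otherwise $M\le W(q)\le5eH$. In both cases $M\le14H$. Integrating by parts,
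$$\int_{x_0}^1u_+\,nx^k\,dx=nx_0^kW(x_0)+nk\int_{x_0}^1x^{k-1}W\,dx\le14nkH .$$
The lemma follows because $k/(k-1)\le2$. ∎

## 3. Stability in a simplicial cone

**Lemma 3.** *Let $\Delta=\operatorname{co}(0,e_1,\dots,e_n)$, where $e_1,\dots,e_n$ is any basis, and let $\kappa\le N^{-10n}$. Let $A,B$ be compact sets with*
$$(1-\kappa)\Delta\cup\{e_1,\dots,e_n\}\subset A\subset\Delta,\qquad(1-\kappa)\Delta\subset B\subset(1+\kappa)\Delta .$$
*Then*
$$|\Delta\setminus A|\le\frac{Cn^2}{ts^k}\Big[|tA+sB|-\big(t|A|^{1/n}+s|B|^{1/n}\big)^n\Big].$$

**Proof.** Let $c=(|B|/|A|)^{1/n}=1+O(\kappa)$. Replace $B$ by $B/c$ and $t$ by $t/(t+sc)$. This divides the bracket by $(t+sc)^n\in[1/2,2]$, changes $ts^k$ by a factor of at most $2$, and replaces $\kappa$ by $3\kappa$. So it suffices to treat the case $|A|=|B|$ under the weaker assumption $\kappa\le N^{-5n}$.

Use coordinates in the basis $(e_i)$, and normalize the measure so that $|\Delta|=1$. Write
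$$|A|=|B|=m=1-\gamma,\qquad S=tA+sB,\qquad|S|=m(1+\delta),\qquad x_0=\frac1{4n^2}.$$
Since $sx_0\ge N^{-3}$, we have $\delta\le4n\kappa\le(sx_0)^n/2$.

*Quantiles.* Fix $i\in\{1,\dots,n\}$. For $0<\lambda\le1$, let $\alpha(\lambda)$ be the largest $r$ with $|A\cap\{x_i\ge r\}|=m\lambda^n$. Put $\alpha(0)=\max_Ax_i$. Define $\beta$ from $B$ in the same way. Then $\alpha(1)=\beta(1)=0$, and $\alpha(0)=1$ because $e_i\in A$.

Comparison with $(1\pm\kappa)\Delta$ gives $|1-\lambda-\alpha(\lambda)|\le2\kappa$. The $x_i$-marginal of $1_A$ has density at least $n(1-\kappa-r)_+^k$ at $r\ge0$. Hence, for $sx_0/2\le\lambda_1<\lambda_2\le1$,
$$0\le\alpha(\lambda_1)-\alpha(\lambda_2)\le\frac{\lambda_2^n-\lambda_1^n}{n(\lambda_1-3\kappa)^k}.$$
So $\alpha$ is $2$-Lipschitz on $[sx_0/2,1]$. The same holds for $\beta$, and thus for $F=t\alpha+s\beta$.

*Approximate concavity.* Let $\nu=t\lambda+s\mu\ge sx_0$ and $\nu'\in[0,1]$. Apply Brunn–Minkowski to the upper parts of $A$ and $B$, and then to their lower parts:
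$$|S\cap\{x_i\ge t\alpha(\lambda)+s\beta(\mu)\}|\ge m\nu^n,\qquad|S\cap\{x_i\le F(\nu')\}|\ge m(1-\nu'^n).$$
If $\nu'^n<\nu^n-\delta$, these two subsets of $S$ must meet, so $t\alpha(\lambda)+s\beta(\mu)\le F(\nu')$.

Let $\nu'$ increase to $(\nu^n-\delta)^{1/n}$. Since $\delta\le\nu^n/2$, this number exceeds $\nu/2$ and is at least $\nu-2\delta/(n\nu^k)$. Therefore
$$t\alpha(\lambda)+s\beta(\mu)\le F(\nu)+\frac{4\delta}{n\nu^k}.$$
Thus Lemma 2 applies to $u(\lambda)=1-\lambda-\alpha(\lambda)$ and $v(\mu)=1-\mu-\beta(\mu)$, with $D=4\delta/n$.

*The centroid.* For every $\lambda$,
$$\lambda^n+n\lambda^ku(\lambda)\le(1-\alpha(\lambda))^n=|\Delta\cap\{x_i\ge\alpha(\lambda)\}|\le\lambda^n+\gamma .$$
So $n\lambda^ku(\lambda)\le\gamma$. Using this on $[0,x_0]$ and Lemma 2 on $[x_0,1]$, we obtain
$$\frac1m\int_Ax_i=\int_0^1\alpha(\lambda)\,n\lambda^k\,d\lambda\ge\frac1{n+1}-x_0\gamma-\frac{112\,\delta}{ts^k}.$$

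Let $\ell(x)=\sum_{i=1}^nx_i-\frac n{n+1}$. Then $\int_\Delta\ell=0$, and $\ell\ge\frac1{n+1}-\kappa\ge\frac1{2n}$ on $\Delta\setminus A$. Summing the last display over $i$ gives
$$\frac\gamma{2n}\le\int_{\Delta\setminus A}\ell=-\int_A\ell\le\frac\gamma{4n}+\frac{112\,nm\delta}{ts^k}.$$
Hence $\gamma\le448n^2m\delta/(ts^k)$. ∎

## 4. Sets sandwiched between nearby convex bodies

In this section $K$ is isotropic, and Lebesgue measure is multiplied by a constant so that $|K|=1$. Let $\sigma$ be the probability measure on $\partial K$ for which
$$\int f=\int_{\partial K}\int_0^\infty f(r\xi)\,nr^{n-1}\,dr\,d\sigma(\xi).$$
Let $A,B$ be polyhedral sets of volume one, and put $S=tA+sB$. Assume
$$(1-\eta)K\subset A,B\subset(1+\eta)K,\qquad|S|\le1+\delta,\qquad\delta\le\eta^{n+2},\qquad\eta\le N^{-C_0n}.\tag{H}$$
Here $C_0$ is a large absolute constant. No other constant in this section depends on it, so quantities of size $N^{Cn}\eta$ are as small as we need.

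Put $P=\operatorname{co}A$, $Q=\operatorname{co}B$ and $\gamma=|P\setminus A|+|Q\setminus B|$. Let $p,q$ be the radial functions of $P,Q$ on $\partial K$, so that $P=\{r\xi:\xi\in\partial K,\ 0\le r\le p(\xi)\}$. Let $Z$ be the star-shaped set with radial function $\rho=tp+sq$.

**Lemma 4.** *After translating $A$ and $B$ by suitable vectors of size $O_*(\eta)$,*
$$\int(p-q)^2\,d\sigma\le C\psi^2\delta/\tau+O_*(\eta)\gamma .$$

**Proof.** *Step 1: transport.* By Brenier's theorem [B], there is a convex $\varphi:\mathbb R^n\to\mathbb R$ such that, if $X$ is uniform on $A$, then $Y=\nabla\varphi(X)$ is uniform on $B$. Moreover $X=\nabla\varphi^*(Y)$ almost surely.

We use Minty's parametrization of $\partial\varphi$. Every $z\in\mathbb R^n$ is uniquely of the form $tx(z)+sy(z)$ with $y(z)\in\partial\varphi(x(z))$. Indeed, $x(\cdot)$ is the gradient of the Legendre transform of $t|\cdot|^2/2+s\varphi$. It is therefore Lipschitz, with symmetric derivative $0\le Dx\le I/t$ almost everywhere.

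Put $w=y-x$, so that
$$x=z-sw,\qquad y=z+tw .$$
The matrix $Dw$ is symmetric, with eigenvalues $\zeta_j\in[-1/t,1/s]$. In particular, its Hilbert–Schmidt norm satisfies $|Dw|\le\sqrt n/\tau$.

Let $G=\{z:x(z)\in A,\ y(z)\in B\}$, a compact subset of $S$. Almost every point of $A$ has exactly one preimage under $x(\cdot)$, and that preimage lies in $G$. The same holds for $B$ and $y(\cdot)$. By the area formula, for every Borel set $U\subset G$,
$$\int_U\det Dx=\mathbb P(tX+sY\in U)=\int_U\det Dy .$$
Thus $J:=\det Dx=\det Dy$ almost everywhere on $G$, and $\int_GJ=1$. Writing $J=J^tJ^s$, we get
$$J=\exp\Big(-\sum_jg(\zeta_j)\Big),\qquad g(\zeta)=-t\log(1-s\zeta)-s\log(1+t\zeta).$$

The function $g$ is convex, with $g(0)=g'(0)=0$ and $g''\ge ts/4$ on $[-1,1]$. So $g(\zeta)\ge\frac{ts}8\min(\zeta^2,1)$, and hence $1-J\ge\frac\tau{32}\min(|Dw|^2,1)$. Since $|S\setminus G|+\int_G(1-J)\le\delta$, we conclude that
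$$|S\setminus G|\le\delta,\qquad\int_S\min(|Dw|^2,1)\le32\delta/\tau .\tag{6}$$

*Step 2: the translation.* Let $K_0=(1-\eta)K\subset S$. Let $b$ be a vector of medians of the coordinates of $w$ on $K_0$. Apply the inequality defining $\psi$, which also holds on $K_0$, to the functions $(w_j-b_j)|w_j-b_j|$. Summing over $j$ gives
$$\int_{K_0}|w-b|^2\le2\psi\int_{K_0}|w-b|\,|Dw| .\tag{7}$$
By Cauchy–Schwarz, (6) and the bound $|Dw|\le\sqrt n/\tau$, the left side is $O_*(\delta)=O_*(\eta^{n+2})$.

For $z\in K_0$, the set $(1-\eta)z+\eta K_0\subset K_0$ has measure at least $\eta^n/2$. It therefore contains a point where $|w-b|=O_*(\eta)$. Since $w$ is $\tau^{-1}$-Lipschitz, $|w-b|=O_*(\eta)$ at all points within distance $O_*(\eta)$ of $K$. Also $\mathbb E\,w(tX+sY)=\mathbb EY-\mathbb EX=O_*(\eta)$ by (H). It follows that $b=O_*(\eta)$.

Replace $A,B$ by $A+sb,\ B-tb$, and replace $x,y,w$ by $x+sb,\ y-tb,\ w-b$. The sets $S$ and $G$ are unchanged, and (7) now holds with $b=0$. From now on $P,Q,p,q,\rho,Z$ refer to the translated sets. For some $\eta_1$ with $\eta\le\eta_1=O_*(\eta)$, we have
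$$(1-\eta_1)K\subset A,B\subset(1+\eta_1)K,\qquad|w|=O_*(\eta)\ \text{ on }(1+\eta_1)K .\tag{8}$$

*Step 3: rays.* Write $A_\xi=\{r\ge0:r\xi\in A\}$, and similarly for $B$ and $S$. Then $tA_\xi+sB_\xi\subset S_\xi\cap[0,\rho]$. The one-dimensional Brunn–Minkowski inequality gives
$$|[0,\rho]\setminus S_\xi|\le t\,|[0,p]\setminus A_\xi|+s\,|[0,q]\setminus B_\xi| .$$
All three sets lie in $[1-\eta_1,1+\eta_1]$. Integrating, we get $|Z\setminus S|\le2\gamma$, and so $|Z\setminus G|\le\delta+2\gamma$.

Put $r_1=1-3\eta_1$, and define
$$e(\xi)=|\{r\in[r_1,\rho]:r\xi\notin G\}|,\qquad w^*(\xi)=\max_{r_1\le r\le\rho}|w(r\xi)| .$$
Then $e\le4\eta_1$ and $\int e\,d\sigma\le\delta+2\gamma$. We claim that
$$|p-q|\le2w^*+e/\tau .\tag{9}$$

If the segment $[r_1,\rho]\xi$ misses $G$, then $e\ge2\eta_1\ge|p-q|$, and (9) holds. Otherwise let $z=r\xi$ be its outermost point in $G$, so that $\rho-r\le e$. The body $Q$ contains both $z+tw(z)$ and $B(0,1-\eta_1)$. By convexity, $r\le q+2t|w(z)|$. Hence
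$$t(p-q)=\rho-q\le e+2tw^* .$$
In the same way, $z-sw(z)\in P$ gives $s(q-p)\le e+2sw^*$. This proves (9).

*Step 4: a trace estimate.* Let $\Omega=Z\cup K_0$ and $T=\int_\Omega|w||Dw|$. For $f(r)=|w(r\xi)|^2$ and $0\le r'\le r_1$, we have
$$(w^*)^2\le f(r')+\int_{r'}^\rho|f'| .$$
Integrating against $nr'^{\,n-1}dr'$ over $[0,r_1]$ gives
$$r_1^n(w^*)^2\le\int_0^{r_1}f\,nr^{n-1}dr+\int_0^\rho r^n|f'|\,dr .$$
Here $r_1^n\ge1/2$. Since $r|\xi|\le2n$, we also have $r^n|f'|\le4|w||Dw|\,nr^{n-1}$ almost everywhere. Integrating in $\xi$ and using (7),
$$\int(w^*)^2d\sigma\le12\psi T,\qquad\int_\Omega|w|^2\le\int_{K_0}|w|^2+\int(w^*)^2d\sigma\le14\psi T .$$

Split $\Omega$ into $\Omega\cap S\cap\{|Dw|\le1\}$ and the rest. On the first part, use Cauchy–Schwarz and (6). The rest has measure at most $2\gamma+32\delta/\tau$, and there $|w||Dw|=O_*(\eta)$ by (8). Thus
$$T\le(14\psi T)^{1/2}(32\delta/\tau)^{1/2}+O_*(\eta)(\delta+\gamma).$$
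It follows that $T\le C\psi\delta/\tau+O_*(\eta)\gamma$. Finally, $\int e^2d\sigma=O_*(\eta)(\delta+\gamma)$, so the lemma follows from (9). ∎

**Proposition 5.** *Under (H), the estimates (1) and (2) hold.*

**Proof of (1).** Translate the sets as in Lemma 4. Triangulate $\partial P$ using only vertices of $P$; these belong to $A$. Let $\Gamma_j$ be the cones from the origin over the $(n-1)$-simplices, and put
$$A_j=A\cap\Gamma_j,\quad B_j=B\cap\Gamma_j,\quad a_j=|A_j|,\quad b_j=|B_j|,\quad\sigma_j=|K\cap\Gamma_j| .$$
By (8), Lemma 3 applies to $A_j,B_j$, with $\Delta=P\cap\Gamma_j$ and $\kappa=3\eta_1$. We have $tA_j+sB_j\subset S\cap\Gamma_j$ and $(ta_j^{1/n}+sb_j^{1/n})^n\ge a_j^tb_j^s$. Summing over $j$ gives
$$|P\setminus A|\le\frac{Cn^2}{ts^k}\Big[\delta+\sum_j\big(ta_j+sb_j-a_j^tb_j^s\big)\Big].$$

Since $a_j,b_j\in[\sigma_j/2,2\sigma_j]$, Taylor's formula bounds the $j$-th summand by $Cts(a_j-b_j)^2/\sigma_j$. Let $\gamma_j=|(P\setminus A)\cap\Gamma_j|+|(Q\setminus B)\cap\Gamma_j|$. Then $\gamma_j=O_*(\eta)\sigma_j$, and
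$$|a_j-b_j|\le2n\int_{\Gamma_j\cap\partial K}|p-q|\,d\sigma+\gamma_j .$$
By Cauchy–Schwarz,
$$\sum_j\frac{(a_j-b_j)^2}{\sigma_j}\le8n^2\int(p-q)^2d\sigma+O_*(\eta)\gamma .$$
Lemma 4 now yields
$$|P\setminus A|\le\frac{Cn^4\psi^2\delta+O_*(\eta)\gamma}{ts^k}.\tag{10}$$

The symmetric argument bounds $|Q\setminus B|$, with $st^k$ in the denominator. Both denominators are at least $N^{-n}$. Adding the two bounds gives $\gamma\le N^{Cn}\delta+\gamma/2$. Therefore
$$\gamma\le N^{Cn}\delta,\qquad O_*(\eta)\gamma\le\delta,\qquad\int(p-q)^2d\sigma\le C\psi^2\delta/\tau .\tag{11}$$
Substituting into (10) and its counterpart proves (1).

**Proof of (2).** Let $R=tP+sQ$, with radial function $\bar\rho\ge\rho$. We first show that
$$|R|-|Z|\le4(|S|-|Z|)+C4^n\gamma .\tag{12}$$
The argument uses only that $P\supset A$ and $Q\supset B$ are convex, and that all four sets lie between $(1\pm O_*(\eta))K$. By approximation from outside, we may assume in proving (12) that $P$ and $Q$ are smooth with positive curvature.

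Define $m_A(\xi)=\int_{[0,p]\setminus A_\xi}nr^{n-1}dr$, and extend it to be constant on rays. Then $\int m_A\,d\sigma=|P\setminus A|$. Define $m_B$ similarly.

Given $\xi\in\partial K$, let $u$ be the outer unit normal of $R$ at $z=\bar\rho(\xi)\xi$. Then $z=tx+sy$, where $x=\nabla h_P(u)$, $y=\nabla h_Q(u)$, and $h$ denotes the support function. For $\theta\in[1/3,2/3]$, put
$$x_\theta=(1-\theta)x+\theta p(\xi)\xi\in P,\qquad y_\theta=(1-\theta)y+\theta q(\xi)\xi\in Q .$$
Then $tx_\theta+sy_\theta=\rho_\theta\xi$, where $\rho_\theta=(1-\theta)\bar\rho+\theta\rho$. Taking scalar products with $u$ shows that $x_\theta$ and $y_\theta$ have $K$-gauge at least $1-O_*(\eta)$.

For $0\le r\le1$, the point $r\rho_\theta\xi$ lies in $S$ unless $rx_\theta\in P\setminus A$ or $ry_\theta\in Q\setminus B$. Consequently
$$\begin{aligned}\int_{S_\xi}nr^{n-1}dr&\ge\rho_\theta^n-4m_A(x_\theta)-4m_B(y_\theta)\\&\ge\rho^n+\tfrac14(\bar\rho^{\,n}-\rho^n)-4m_A(x_\theta)-4m_B(y_\theta).\end{aligned}\tag{13}$$

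The point $x_\theta$ is a positive multiple of $x+cz$, where $c=\theta p/((1-\theta)\bar\rho)$. Here $c\in[1/3,3]$ and $dc/d\theta\ge1$. So
$$\int_{1/3}^{2/3}m_A(x_\theta)\,d\theta\le\int_{1/3}^3m_A(x+cz)\,dc .$$

For a smooth, positively curved body $L$ with radial function $\rho_L$, the Gauss map carries $\rho_L^n\,d\sigma$ to the cone-volume measure [S]
$$dV_L=c_K\,h_L\det\big(D^2h_L|_{u^\perp}\big)\,du ,$$
where $c_K$ depends only on the normalization of the measure. Fix $c\in[1/3,3]$ and take $L=P+cR$. Then $x+cz=\nabla h_L(u)$ and $V_L\ge c^nV_R$. Hence
$$\int m_A(x+cz)\,d\sigma\le2\int m_A(\nabla h_L)\,dV_R\le2c^{-n}\int m_A\,\rho_L^n\,d\sigma\le4^{n+1}|P\setminus A| .$$
The same argument applies to $m_B$. Averaging (13) over $\theta$ and $\xi$ proves (12).

Return to the original $P$ and $Q$. By Taylor's formula and (11),
$$|Z|\ge t|P|+s|Q|-Cn^2ts\int(p-q)^2d\sigma\ge1-Cn^2\psi^2\delta .$$
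So (11) and (12) give $|R|\le1+N^{Cn}\delta$. The function $\theta\mapsto\log|\theta P+(1-\theta)Q|$ is concave and nonnegative on $[0,1]$. Therefore
$$\log\Big|\frac{P+Q}2\Big|\le\frac{\log|R|}{2\tau}\le N^{Cn}\delta\le\sqrt\delta .$$

Let $M=\operatorname{co}(P\cup Q)$. The convex set $P+Q$ contains $(P\cup Q)+(P\cap Q)$, and hence contains $M+(P\cap Q)$. Brunn–Minkowski gives
$$|M|\,|P\cap Q|\le\Big|\frac{P+Q}2\Big|^2\le e^{2\sqrt\delta}.$$
By (11),
$$|P\cap Q|\ge1-2n\int|p-q|\,d\sigma\ge1-Cn\psi\sqrt{\delta/\tau}.$$
These two inequalities prove (2). ∎

## 5. Proof of Theorem 1

Fix $\eta=(2N)^{-C_0n}$ and $\varepsilon=\eta^{3n}$. For sets of volume one, define
$$d(A,B)=\inf\big\{|A\triangle K|+|(B+x)\triangle K|:\ x\in\mathbb R^n,\ K\text{ a convex polytope},\ |K|=1\big\}.$$
This quantity is continuous under $L^1$ convergence of $A$ and $B$.

### Step 1. Estimates (1) and (2) hold for polyhedral pairs with $\delta<\varepsilon$ and $d<\varepsilon$

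Translate $B$, apply an affine map, and renormalize the measure. We may then assume $|A\triangle K|+|B\triangle K|<\varepsilon$, where $K$ is an isotropic polytope with $|K|=1$. Put $S=tA+sB$ and $\eta'=\tau\eta/4$.

*We claim that $A,B\subset(1+\eta')K$.* Since $A\cap B\subset S$, we have $|S\setminus K|\le2\varepsilon$. Hence $|(ta+sK)\setminus K|\le3\varepsilon$ for every $a\in A$.

Suppose some $a\in A$ lies outside $(1+\eta')K$. Choose a linear functional $\ell$ and a point $z_0\in K$ with $\max_K\ell=\ell(z_0)=1$ and $\ell(a)>1+\eta'$. We have $\ell\ge-(n+1)$ on $K$. With $\theta=\tau\eta'/(n+2)$, it follows that $\ell>1$ on
$$ta+s\big((1-\theta)z_0+\theta K\big).$$
This subset of $(ta+sK)\setminus K$ has volume $(s\theta)^n\ge\eta^{2n}>3\varepsilon$, a contradiction. The argument for $B$ is the same.

*We claim that $(1-\eta')K\subset S$.* Let $z\in(1-\eta')K$ and $U=\frac{\eta'}{n+1}K$. For $u\in U$, both $z+su$ and $z-tu$ lie in $K$. The set of $u\in U$ with $z+su\notin A$ or $z-tu\notin B$ has measure at most $\varepsilon\tau^{-n}<|U|$. Any other $u\in U$ gives $z=t(z+su)+s(z-tu)\in S$.

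*Filling in.* Let $A'=A\cup(1-\eta/2)K$ and $B'=B\cup(1-\eta/2)K$. Since $\tau\eta/2=2\eta'$, the two claims imply $tA'+sB'=S$.

Write $|A'|=a^n$ and $|B'|=b^n$, so that $a,b\ge1$. Brunn–Minkowski gives $a^{nt}b^{ns}\le1+\delta$, whence
$$a^n\le1+2\delta/t,\qquad b^n\le1+2\delta/s .$$
The pair $(A'/a,B'/b)$ satisfies (H) with weight $t'=ta/(ta+sb)$ and the same $\delta$. The ratios $t'/t$ and $(1-t')/s$ are $1+O(\delta/\tau)$. So Proposition 5 gives (1) and (2) for this pair, also with $t$ in place of $t'$. The estimates pass to $(A,B)$, because
$$|\operatorname{co}A|\le a^n|\operatorname{co}(A'/a)|,\qquad|\operatorname{co}B|\le b^n|\operatorname{co}(B'/b)|,$$
$$1+\omega(A,B)\le\max(a,b)^n\big(1+\omega(A'/a,B'/b)\big).$$

### Step 2. Approximation

Every measurable pair $(A,B)$ of volume one is an $L^1$ limit of polyhedral pairs $(A_i,B_i)$ of volume one such that:

- $\limsup\delta(A_i,B_i)\le\delta(A,B)$;
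- $|\operatorname{co}A_i|$, $|\operatorname{co}B_i|$ and $\omega(A_i,B_i)$ converge to the corresponding quantities for $(A,B)$, which may be infinite.

To see this, first choose increasing compact subsets of $A$ and $B$, of equal volumes tending to one, whose unions are dense in $A$ and $B$. The three hull volumes converge monotonically. For the common hull, note that if the volumes stay bounded then so do the optimal translations, and we may pass to a convergent subsequence.

Next, cover each compact set by the closed cubes of a fine grid that meet it, and dilate to volume one. As the mesh tends to zero, these pairs converge to a common dilate of the compact pair, both in $L^1$ and in the Hausdorff metric. Under Hausdorff convergence, volume is upper semicontinuous on compact sets and continuous on convex ones. A diagonal sequence has the required properties.

Step 1 therefore extends to all measurable pairs with $\delta<\varepsilon$ and $d<\varepsilon$.

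Also $d\le4\omega$, as one sees by choosing a convex subset of volume one in the common hull and approximating it by polytopes. So (2) gives, for all measurable pairs,
$$\delta(A,B)<\varepsilon^3\ \text{ and }\ d(A,B)<\varepsilon\quad\Longrightarrow\quad d(A,B)\le\varepsilon/2 .\tag{14}$$

### Step 3. Removing the hypothesis on $d$

Let $A,B$ be polyhedral with $\delta(A,B)<\varepsilon^3$. We use the sliding form of Steiner symmetrization [BLL].

Fix a direction. On each line in that direction, a polyhedral set is a finite union of compact intervals. Move each interval with velocity equal to minus the coordinate of its centre, and merge intervals when they touch. This produces Borel sets $A^h,B^h,S^h$ for $0\le h\le\infty$, where $h=\infty$ denotes the Steiner symmetral. Volumes are preserved, the dependence on $h$ is $L^1$-continuous by dominated convergence, and the Steiner symmetrals are again polyhedral.

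The inclusion $tA^h+sB^h\subset S^h$ persists along the flow. Indeed, for intervals $I_1,I_2,I_3$ with centres $c_1,c_2,c_3$, the inclusion $tI_1+sI_2\subset I_3$ means
$$|tc_1+sc_2-c_3|\le\tfrac12\big(|I_3|-t|I_1|-s|I_2|\big).$$
Between merging times, the left side decays exponentially and the right side is constant. On any three lines there are only finitely many merging times, and we restart the argument at each one. At $h=\infty$, the inclusion follows from the one-dimensional Brunn–Minkowski inequality. Thus $\delta(A^h,B^h)\le\delta(A,B)$ for all $h$.

Finitely many Steiner symmetrizations bring $A$ arbitrarily close in $L^1$ to the centred ball of volume one [BLL]. Further ones do the same for $B$. These keep $A$ close to the ball, because Steiner symmetrization is an $L^1$ contraction that fixes it.

Concatenating the flows, we obtain a continuous path from $(A,B)$ to a pair with $d<\varepsilon/2$, along which the deficit stays below $\varepsilon^3$. By (14), $d$ takes no value in $(\varepsilon/2,\varepsilon)$ on this path. Hence $d(A,B)\le\varepsilon/2$.

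By the approximation in Step 2, $d(A,B)\le\varepsilon/2$ for every measurable pair with $\delta(A,B)<\varepsilon^3$. So (1) and (2) hold for all such pairs. Since $\varepsilon^3=(2N)^{-9C_0n^2}$, Theorem 1 follows. ∎
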